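\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Mat}{{\rm Mat}(N,\C)}
\newcommand{\tr}{{\rm tr}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\nrm}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\pf}{\noindent\underline{\em Proof:}\quad}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Global regularity of half-wave maps\\ with anisotropic exchange and external fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the one-dimensional energy-critical half-wave maps equation with values in the
sphere or in a complex Grassmannian. We add to it an arbitrary exchange interaction with
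real-analytic kernel and an arbitrary real-analytic, time-dependent external field.
We prove that every smooth initial configuration generates a unique global smooth solution.
No smallness, decay or periodicity is assumed, and the proof uses neither a conserved quantity
nor an isospectral operator. It is based on parallel transport along complex rays of large slope.
The result applies to XXZ and XYZ anisotropic exchange kernels, to the intermediate Heisenberg
ferromagnet, to any number of coupled layers, and to the half-wave maps equation on the boundary
of a simply connected planar domain with analytic boundary.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Our subject is the spin field equation
\begin{equation}\label{eq}
\p_tS=\frac i2\,\big[S,\ |D|S+h\big]\,,\qquad S(t,x)\in\Mat\,,\quad S^*=S\,,\quad S^2=1\,,
\end{equation}
where $x\in\R$, $D=-i\p_x$, and
\begin{equation}
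|D|f(x)=\frac1\pi\,{\rm p.v.}\!\int_\R\frac{f(x)-f(y)}{(x-y)^2}\,dy\,.
\end{equation}
The Hermitian matrix $h$ is the sum of an exchange field and an external field:
\begin{equation}\label{h}
h(t,x)=\int_\R K(x,y)\,S(t,y)\,dy+b(t,x)\,.
\end{equation}
Here $K(x,y)$ is a linear map of $\Mat$ which preserves Hermitian matrices, and $b$ is Hermitian.
For $N=2$ put $S=-\vec s\cdot\vec\sigma$ and $h=-\vec h\cdot\vec\sigma$, with the Pauli matrices
$\vec\sigma$. Then (\ref{eq}) becomes
\begin{equation}\label{vec}
\p_t\vec s=\vec s\times\big(|D|\vec s+\vec h\,\big)\,,\qquad |\vec s\,|=1\,.
\end{equation}

The case $h=0$ is the half-wave maps equation. It was obtained by T.~Zhou and M.~Stone \cite{ZS}
from the classical Haldane--Shastry chain, and its solitary waves were classified by E.~Lenzmann and
A.~Schikorra \cite{LS}. The equation is quasilinear and has no dispersion. Its energy, the square of the
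$\dot H^{1/2}$ norm, is scale invariant and does not prevent concentration. The basic question
is therefore whether large smooth solutions can become singular in finite time.

Small data are treated in high space dimensions in \cite{KS}, and global weak solutions on the line are
constructed in \cite{Liu}. The large data well-posedness results that we know of rest on complete
integrability. P.~G\'erard and E.~Lenzmann found a Lax pair \cite{GL1}. They used it, together with an explicit
formula, to solve the equation globally for rational data \cite{GL2} and to construct a flow in the
energy space on the circle \cite{GL3}. The intermediate Heisenberg ferromagnet equations of
B.~Berntson, R.~Klabbers, E.~Langmann and J.~Lenells \cite{BKL,BLL} are of the form (\ref{eq}) for special kernels
$K$, and a Lax pair is given in \cite{BKL}. For general $K$ and $b$ no Lax pair is available, and the energy need not
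be conserved. We know of no large data regularity result in this setting.

We assume only that the perturbation is analytic. Namely, there is $\rho>0$ such that

\begin{itemize}
\item[(A1)] $K(z,y)$ is continuous for $|\im z|<2\rho$, $y\in\R$, holomorphic in $z$, and
$|K(z,y)|\le{\rm const}\,(1+|z-y|^2)^{-1}$;
\item[(A2)] $b(t,z)$ is bounded and holomorphic for $|\im z|<2\rho$, and depends continuously on $t\in\R$ in the
supremum norm.
\end{itemize}

\noindent Let $C_b^\infty$ be the space of smooth functions on $\R$ which are bounded together with all their derivatives.

\begin{theorem}\label{main}
Assume (A1) and (A2). For every $S_0\in C_b^\infty$ with $S_0^*=S_0$ and $S_0^2=1$,
equation (\ref{eq})--(\ref{h}) has a unique solution $S\in C^1(\R;C_b^\infty)$ with $S(0)=S_0$.
\end{theorem}

The data may have finite energy, or be periodic, quasi-periodic or step-like.
The integrable equations are special cases, and we claim no priority for them. The content of the
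theorem is that regularity does not depend on integrability. The main estimate (Proposition \ref{apriori})
holds on a time interval whose length depends on $h$ alone, and not on the size of the solution.

The proof starts from the identity
\begin{equation}\label{introid}
G^*\,\big(\la-S(t,x)\big)\,G=\la-S_0(x+\la t)\,,\qquad\la\in\R\,,
\end{equation}
where $G$ is a parallel transport along the ray of slope $\la$ ending at $(t,x)$.
For $h=0$ this is a zero curvature form of the Lax equation of \cite{GL1}.
Zero curvature equations for boundary values of holomorphic functions are familiar from the intermediate long
wave hierarchy \cite{LR}. The idea of recovering a field from the transport along a family of lines, as a holomorphic function of their slope,
belongs to twistor theory \cite{Ward}.

Identity (\ref{introid}) holds for every Hermitian $h$. If $h$ is analytic and $t$ is small, then $G$ is holomorphic
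in a wide strip $0<\im\la<R$. On the upper edge of the strip, $G$ grows at most like a small power of the
inverse length scale of the solution. On the real axis, $G$ is bounded for $|\la|\geq2$, since both sides of
(\ref{introid}) are definite there. Unique continuation carries these bounds to the remaining real $\la$,
and a contour integral then recovers $\p_xS$.

Section \ref{s2} lists examples of kernels and gives the local theory.
In Section \ref{s3} we construct and estimate $G$. Theorem \ref{main} is proved in Section \ref{s4}.
In Section \ref{s5} we apply it to the Dirichlet-to-Neumann operator of a planar domain.

\paragraph{Notation.} For matrices $|\cdot|$ is the operator norm. We write $\langle\la\rangle=1+|\la|$ and
\begin{equation}
[f]=\sup_{x\ne x'}\frac{|f(x)-f(x')|}{|x-x'|^{1/2}}\,,\qquad
\|f\|_{C^{3/2}}=\sup|f|+\sup|f'|+[f']\,.
\end{equation}

\section{Kernels and local solutions}\label{s2}

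We first show what assumption (A1) allows, and then treat an arbitrary kernel for short times.

\subsection{Examples}

\noindent$\bullet$ \underline{Finite depth}. For $\delta>0$ we have $D\coth(\delta D)=|D|+K_\delta*$, where
\begin{equation}\label{Kd}
K_\delta(x)=\frac1{\pi x^2}-\frac{\pi}{4\delta^2\sinh^2(\pi x/2\delta)}\,.
\end{equation}
This function is holomorphic for $|\im x|<2\delta$ and is $O(|x|^{-2})$ at infinity in any narrower strip. So (A1) holds for
the intermediate Heisenberg ferromagnet
\begin{equation}
\p_t\vec s=\vec s\times D\coth(\delta D)\,\vec s\,.
\end{equation}
The identities $\tanh u=2\coth2u-\coth u$ and $1/\sinh u=\coth(u/2)-\coth u$ show that
$D\tanh(\delta D)-|D|$ and $D/\sinh(\delta D)$ also have kernels satisfying (A1).

\medskip
\noindent$\bullet$ \underline{Anisotropic exchange}. Let $\Lambda_a=|D|+K^{(a)}*$, $a=1,2,3$, with any three
real kernels satisfying (A1). Theorem \ref{main} applies to the XYZ equation
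\begin{equation}
\p_t\vec s=\vec s\times\big(\Lambda_1s_1,\ \Lambda_2s_2,\ \Lambda_3s_3\big)\,.
\end{equation}
For instance, one may take $\Lambda_a=D\coth(\delta_aD)$ with three unrelated depths. The choice
$\Lambda_1=\Lambda_2=D\tanh(\delta D)$, $\Lambda_3=D\coth(\delta D)$ gives kernels proportional to the derivatives of
$1/\sinh$ and $\coth$, that is, of the entries of the XXZ classical $r$-matrix. Spin chains with
interactions of this kind appear in \cite{SZ}.

\medskip
\noindent$\bullet$ \underline{Coupled layers}. Block-diagonal $S$ and $h$ give the systems
\begin{equation}
\p_t\vec s_j=\vec s_j\times\Big(|D|\vec s_j+\sum_{l=1}^nK_{jl}*\vec s_l\Big)\,,\qquad j=1,\dots,n\,,
\end{equation}
with arbitrary kernels $K_{jl}$ satisfying (A1). Take $n=2$, $K_{11}=K_{22}=K_\delta$ and $K_{12}=K_{21}=K_{\delta/2}-K_\delta$.
Up to the sign of $\vec s_2$ and the direction of time, this is the non-chiral equation of \cite{BKL}.

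\medskip
\noindent$\bullet$ \underline{Kernels on the circle}. Let $k(x,y)$ be real-analytic and $2\pi$-periodic in each variable. Put
\begin{equation}\label{per}
K(x,y)=k(x,y)\,\psi(x-y)\,,\qquad \psi(x)=\pi^{-1/2}\int_0^{2\pi}e^{-(x-u)^2}du\,.
\end{equation}
Then (A1) holds. Since $\sum_n\psi(x+2\pi n)=1$, the kernel $K$ acts on periodic functions as
$\int_0^{2\pi}k(x,y)\,\cdot\,dy$. If $S_0$ and $b$ are $2\pi$-periodic, so is the solution, by uniqueness.

\subsection{General kernel}

The following statement is standard, but we include the argument because the data do not decay.

\begin{prop}\label{local}
Under the assumptions of Theorem \ref{main} there is a unique maximal solution $S\in C^1([0,T_*);C_b^\infty)$, $T_*>0$.
If $T_*<\infty$, then $\sup_{t<T_*}\|S(t)\|_{C^{3/2}}=\infty$.
\end{prop}

\pf We work on a bounded time interval. Fix an even $\eta\in C_c^\infty(-1,1)$ with $0\le\eta\le1$ and $\eta=1$ near $0$. For $0\le\nu<1$ put
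\begin{equation}
\Lambda_\nu f(x)=\frac1\pi\,{\rm p.v.}\!\int_{|y|>\nu}\eta(y)\,\frac{f(x)-f(x-y)}{y^2}\,dy\,.
\end{equation}
Scalar multiples of $S$ drop out of the commutator, so (\ref{eq}) is the case $\nu=0$ of
\begin{equation}\label{reg}
\p_tS=\frac i2\,[S,\Lambda_\nu S+g]\,,\qquad g=h-\frac{1-\eta}{\pi y^2}*S\,.
\end{equation}
Let $\|f\|_k=\sup_{x_0}\|f\|_{H^k(x_0,x_0+1)}$. By (A1), (A2) and $|S|=1$, each $x$-derivative of $g$ is bounded
independently of $S$. For two fields $S,\tilde S$ we also have $|g-\tilde g|\le C\|S-\tilde S\|_0$.

The operator $\Lambda_\nu$ is symmetric, its symbol is bounded by $|\xi|$, and its kernel is supported in $[-1,1]$.
Uniformly in $\nu$,
\begin{equation}\label{comm}
\sup|\Lambda_\nu f|\le C\|f\|_{C^{3/2}}\,,\qquad \big\|[\Lambda_\nu,a]\big\|_{L^2\to L^2}\le C\|a\|_{C^{3/2}}\,.
\end{equation}
The first bound follows from Taylor's formula. The second is an elementary case of Calder\'on's commutator estimate \cite{Cal}.
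Indeed, $a(x)-a(x-y)=a'(x)y+O([a']\,|y|^{3/2})$, and the truncated kernels $\eta(y)/y$ have uniformly bounded Fourier transforms.

Let $\varphi$ be a translate of a fixed real cut-off function equal to $1$ on a unit interval. Let $f=\p_x^jS$ with $j\le k$,
and differentiate $\int\varphi^2\,\tr f^2\,dx$ in time. The term with the most derivatives is
$\langle f,a\Lambda_\nu f\rangle$, where $a=i\varphi^2\,{\rm ad}_S$ is skew-symmetric on Hermitian matrices.
It equals $\frac12\langle f,[a,\Lambda_\nu]f\rangle$, so (\ref{comm}) applies to it.
The other terms contain either derivatives of $g$, or products of $\p_x^p(\p_xS)$ and $\p_x^q(\Lambda_\nu S)$ with $p+q=j-1$.
By the Gagliardo--Nirenberg inequality these products have local $L^2$ norm at most $C_k\|S\|_{C^{3/2}}\|S\|_k$.
Taking the supremum over translates gives, for $k\ge2$,
\begin{equation}\label{energy}
\|S(t)\|_k^2\le C_k\|S_0\|_k^2+C_k\int_0^t\|S(s)\|_{C^{3/2}}\,\|S(s)\|_k^2\,ds\,.
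\end{equation}

For $\nu>0$, (\ref{reg}) is an ordinary differential equation in each space $C_b^k$. Its solution is pointwise unitarily conjugate
to $S_0$. It is global, because each derivative satisfies a linear equation with coefficients controlled by lower derivatives.
Since $\|S\|_{C^{3/2}}\le C\|S\|_2$, inequality (\ref{energy}) bounds $\|S\|_2$, and then all $\|S\|_k$, on a time interval
independent of $\nu$. The Arzel\`a--Ascoli theorem gives a solution for $\nu=0$.

The difference $f=S-\tilde S$ of two solutions satisfies
\begin{equation}
\p_tf=\tfrac i2[S,\Lambda_0f]+\tfrac i2[f,\Lambda_0\tilde S+\tilde g]+\tfrac i2[S,g-\tilde g]\,.
\end{equation}
The same computation gives $\|f(t)\|_0^2\le C\int_0^t\|f(s)\|_0^2\,ds$, which proves uniqueness.
The last claim follows from (\ref{energy}) and Gronwall's inequality. \qed

\section{Transport along complex rays}\label{s3}

Let $S\in C^1([0,T);C_b^\infty)$ solve (\ref{eq}), with $S(0)=S_0$. From now on the origin of $h$ plays no role.
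We use only that $h$ is continuous, Hermitian for real $x$, holomorphic in $z$ near the strip $|\im z|\le\rho$, and that
\begin{equation}\label{H}
|h|,\ |\p_zh|,\ |\p_z^2h|\le H\qquad\hbox{for}\quad |\im z|\le\rho\,,\quad 0\le t<T\,,
\end{equation}
with some $H\ge1$. Let $R\ge2$ be a large number, to be chosen later, and assume that
\begin{equation}\label{tau}
T\le\tau:=\frac1R\,\min(\rho,H^{-2})\,.
\end{equation}
Fix $t<T$ and a number $\e\in(0,1]$ such that
\begin{equation}\label{eps}
[\p_xS(s)]\le\e^{-3/2}\qquad\hbox{for}\quad 0\le s\le t\,.
\end{equation}
Thus $\e$ is a lower bound for the length scale of the solution up to time $t$.

Two kinds of constants will appear. The letters $c,c_0,c_1$ denote \emph{absolute} constants; in particular they do not depend on $R$.
The letters $C,C_1$ denote constants that depend only on $R$ and $\|S_0\|_{C^7}$.
No constant depends on $t$, $x$, $\e$ or $h$.

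\subsection{The transport matrix}

For $\im z>0$ put
\begin{equation}\label{W}
W(s,z)=\frac1{2\pi i}\int_\R\frac{S(s,y)}{(y-z)^2}\,dy\,,\qquad A(s,z)=-W(s,z)-\frac i2\,h(s,z)\,.
\end{equation}
Since $S(s)\in C_b^\infty$, the function $W$ is smooth in $z$ up to the real axis, and all its $z$-derivatives are bounded, uniformly for $s\le t$.
By the Plemelj formula its boundary value is $\frac12(\p_xS+i|D|S)$. On the real axis we therefore have
\begin{equation}\label{Areal}
A=-\frac12\,\p_xS-\frac i2\,\big(|D|S+h\big)\,.
\end{equation}

Let $\Sigma=\{\la\in\C:\ 0\le\im\la\le R\}$. For $x\in\R$ and $\la\in\Sigma$ consider the ray
\begin{equation}
z(s)=x+\la(t-s)\,,\qquad 0\le s\le t\,.
\end{equation}
By (\ref{tau}) it stays in the region $0\le\im z\le\min(\rho,H^{-2})$. Define $U(s,s')$ by
\begin{equation}\label{U}
\p_sU(s,s')=A(s,z(s))\,U(s,s')\,,\qquad U(s',s')=1\,,
\end{equation}
and put
\begin{equation}
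G(x,\la)=U(t,0)\,,\qquad B(x,\la)=(\p_xG)\,G^{-1}\,.
\end{equation}
The functions $G$, $G^{-1}$, $\p_\la G$ and $B$ are holomorphic inside $\Sigma$. They are bounded on $\R\times\Sigma$, although so far we
have no useful bounds. On the real axis they are smooth.

\begin{prop}\label{ident}
For real $\la$, with $S=S(t,x)$,
\begin{equation}\label{id1}
G^*(\la-S)\,G=\Phi\,,\qquad \Phi(x,\la):=\la-S_0(x+\la t)\,,
\end{equation}
and
\begin{equation}\label{id2}
(\la-S)B+B^*(\la-S)=\p_xS-\Theta\,,\qquad \Theta(x,\la):=(G^{-1})^*\,S_0'(x+\la t)\,G^{-1}\,.
\end{equation}
\end{prop}

\pf The constraint $S^2=1$ gives $S\,\p_xS+\p_xS\,S=0$. Together with (\ref{Areal}) and (\ref{eq}) this yields, on the real axis,
\begin{equation}
A+A^*=-\p_xS\,,\qquad A^*S+SA=-\frac i2\,\big[S,|D|S+h\big]=-\p_tS\,.
\end{equation}
Hence $A^*(\la-S)+(\la-S)A=\p_tS-\la\,\p_xS$. The right-hand side is the derivative of $S(s,z(s))$ with respect to $s$.
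So $U(s,0)^*\big(\la-S(s,z(s))\big)U(s,0)$ does not depend on $s$, which is (\ref{id1}).
To get (\ref{id2}), differentiate (\ref{id1}) in $x$ and multiply by $(G^{-1})^*$ on the left and by $G^{-1}$ on the right. \qed

\subsection{The upper edge of the strip}

For functions of $x$ introduce the norm
\begin{equation}
\nrm f=\sup|f|+\e^{1/2}[f]\,,\qquad\hbox{so that}\qquad\nrm{fg}\le\nrm f\,\nrm g\,.
\end{equation}

\begin{prop}\label{top}
We have $|\p_xS(t,x)|\le c/\e$ and $\nrm{S(t)}\le c$. There is an absolute constant $c_0$ such that, if $R\ge4c_0$, then on the line $\im\la=R$
\begin{equation}\label{topb}
|G|,\ |G^{-1}|\le3\e^{-1/4}\,,\qquad \nrm{B(\cdot,\la)}\le\frac c{R\,\e}\,.
\end{equation}
\end{prop}

\pf Let $d=\im z>0$. From $|S|=1$ we get $|\p_z^jW|\le c\,d^{-j-1}$ for $j=0,1,2$.
For $j=1,2$, integration by parts gives
\begin{equation}
\p_z^jW=\frac{j!}{2\pi i}\int_\R\frac{\p_xS(s,y)-\p_xS(s,{\rm Re}\,z)}{(y-z)^{j+1}}\,dy\,.
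\end{equation}
So $|\p_z^jW|\le c\,\e^{-3/2}d^{1/2-j}$ by (\ref{eps}). For $d\le\e$ we integrate the bound for $\p_zW$ downwards from height $\e$.
Altogether this gives
\begin{equation}\label{W0}
|W|\le\frac{c_0}{\e+d}\,,\qquad d\ge0\,.
\end{equation}
Since $\p_xS=W+W^*$ on the real axis, $|\p_xS|\le c/\e$. With $|S|=1$ this implies $[S]\le c\,\e^{-1/2}$, so $\nrm S\le c$.

On the rays we have $d\le H^{-2}\le1$, hence $H\le d^{-1/2}$. So the first two derivatives of $h$ obey the same bounds as those of $W$. In terms of $u=d/\e$,
\begin{equation}\label{A12}
|\p_zA|\le c\,\e^{-2}\min(u^{-1/2},u^{-2})\,,\qquad|\p^2_zA|\le c\,\e^{-3}\min(u^{-3/2},u^{-3})\,.
\end{equation}

Now let $\im\la=R$. At the point $z(s)$ we have $d=R(t-s)$, so $|ds|=\e\,du/R$.
From (\ref{U}), (\ref{W0}) and $H\tau\le1$ we obtain
\begin{equation}\label{Ub}
|U(t,s)^{\pm1}|\le e^{1/2}(1+u)^{c_0/R}\le2(1+u)^{1/4}\,.
\end{equation}
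Since $u\le1/\e$, this proves the bounds for $G^{\pm1}$.

Differentiation of (\ref{U}) in $x$ gives
\begin{equation}
B_s:=\p_xU(t,s)\,U(t,s)^{-1}=\int_s^tI(s')\,ds'\,,\qquad I(s):=U(t,s)\,\p_zA(s,z(s))\,U(t,s)^{-1}\,,
\end{equation}
and $B=B_0$. By (\ref{A12}) and (\ref{Ub}),
\begin{equation}
|I|\le c\,\e^{-2}\min(u^{-1/2},u^{-3/2})\,.
\end{equation}
This is integrable in $u$ over $(0,\infty)$, so $|B_s|\le c/(R\e)$. Next,
\begin{equation}
\p_xI=[B_s,I]+U(t,s)\,\p_z^2A\,U(t,s)^{-1}\,,\qquad\hbox{hence}\qquad|\p_xI|\le c\,\e^{-3}u^{-3/2}\,.
\end{equation}
If $|x-x'|=r\e$, the last two bounds give
\begin{equation}
|B(x,\la)-B(x',\la)|\le\frac c{R\e}\int_0^\infty\min\big(u^{-1/2},\,r\,u^{-3/2}\big)\,du=\frac{4c\,r^{1/2}}{R\e}\,.
\end{equation}
This completes the proof of (\ref{topb}). \qed

From now on we assume $R\ge4c_0$.

\subsection{The real axis}

We use two elementary facts about functions of $\la$. Let $\la_0\in\R$, and let $\chi$ be $e^{-(\la-\la_0)^2}$ or its square.
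Write $\hat f(\xi)=\int_\R f(\la)e^{-i\la\xi}d\la$.

\medskip
\noindent$\bullet$ \underline{Contour shift}. Let $f$ be holomorphic inside $\Sigma$, continuous on $\Sigma$ and of polynomial growth.
Suppose that $|f|\le M\langle\la\rangle^p$ for $\im\la=R$, where $p=0$ or $1$. Moving the contour to that line gives
\begin{equation}\label{shift}
|\widehat{\chi f}(\xi)|\le CM\langle\la_0\rangle^p\,e^{-|\xi|}\qquad\hbox{for}\quad\xi\le0\,.
\end{equation}
The function $f(\la)^*$ on $\R$ extends to the lower strip as $f(\bar\la)^*$. It satisfies the same estimate for $\xi\ge0$.

\medskip
\noindent$\bullet$ \underline{Division}. If $f$ is smooth on $\R$ and $g=(\la^2-1)f$, then for $j\le3$
\begin{equation}\label{div}
|\p_\la^jf(\la_0)|\le C\langle\la_0\rangle^{-2}\,\|g\|_{C^{j+1}[\la_0-1,\la_0+1]}\,.
\end{equation}
Near $\pm1$ this follows from $g(\la)/(\la\mp1)=\int_0^1g'(\pm1+\theta(\la\mp1))\,d\theta$. Elsewhere it is obvious.

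\begin{prop}\label{real}
For all real $x$ and $\la$,
\begin{equation}\label{Greal}
|\p_\la^jG|+|\p_\la^jG^{-1}|\le C\e^{-1/4}\qquad(j\le3)\,,
\end{equation}
\begin{equation}\label{Breal}
|B|\le C\e^{-1}\,.
\end{equation}
\end{prop}

\pf Fix $x$ and put
\begin{equation}
m=\sup_{\la\in\Sigma}\max\big(|G|,|G^{-1}|\big)\,,\qquad 1\le m<\infty\,.
\end{equation}

\noindent{\bf Smoothness in $\la$.} Put $X=(\la-S)G$, and $Y=(G^{-1})^*$ for real $\la$. Identity (\ref{id1}) says that
\begin{equation}
X=Y\Phi\qquad\hbox{on }\R\,.
\end{equation}
Let $\chi=e^{-(\la-\la_0)^2}$. Then $|\widehat{\chi Y}(\xi)|\le Cm$ for all $\xi$, and $|\widehat{\chi Y}(\xi)|\le Cm\,e^{-\xi}$ for $\xi\ge0$ by the contour shift.
Since $t\le1$, we also have $|\widehat{\chi\Phi}(\xi)|\le C\langle\la_0\rangle\langle\xi\rangle^{-7}$.
The Fourier transform of $\chi^2X=(\chi Y)(\chi\Phi)$ is a multiple of the convolution of these two transforms. Therefore
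\begin{equation}
|\widehat{\chi^2X}(\xi)|\le Cm\langle\la_0\rangle\langle\xi\rangle^{-6}
\end{equation}
for $\xi\ge0$. For $\xi\le0$ the same bound follows from (\ref{shift}) applied to $X$.
Hence $|\p_\la^jX(\la_0)|\le Cm\langle\la_0\rangle$ for $j\le4$. The constraints $S^2=S_0^2=1$ give
\begin{equation}
(\la^2-1)\,G=(\la+S)\,X\,,\qquad(\la^2-1)\,Y=X\,\big(\la+S_0(x+\la t)\big)\,.
\end{equation}
By (\ref{div}) we conclude that
\begin{equation}\label{lin}
|\p_\la^jG|+|\p_\la^jG^{-1}|\le Cm\qquad\hbox{on }\R\,,\quad j\le3\,.
\end{equation}
It is essential that this bound is linear in $m$.

\medskip
\noindent{\bf Unique continuation.} Let $F$ be $G$ or $G^{-1}$. On the line $\im\la=1$, Cauchy's estimate gives $|\p_\la F|\le m$.
By (\ref{lin}) and the maximum principle for bounded holomorphic functions in a strip,
\begin{equation}\label{lip}
|\p_\la F|\le C_1m\qquad\hbox{for}\quad0\le\im\la\le1\,,
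\end{equation}
with some $C_1\ge1$. Put $\sigma=1/(2C_1)$.

For real $\la$ with $|\la|\ge2$, the Hermitian matrices $\la-S$ and $\Phi$ are definite of the same sign. The moduli of their eigenvalues
lie between $|\la|-1$ and $|\la|+1$. So (\ref{id1}) implies $|F|\le\sqrt3$ on the set $E=\{\la\in\R:|\la|\ge2\}$.

The harmonic measure of $E$ in the strip $0<\im\la<1$ is positive and continuous on the line $\im\la=\sigma$, and tends to $1-\sigma$ at its two ends.
It is therefore bounded below on that line by some $\omega>0$, which depends only on $\sigma$.
The function $\log|F|$ is subharmonic and at most $\log m$. By the two-constants theorem \cite{Ran},
\begin{equation}
|F|\le2\,m^{1-\omega}\qquad\hbox{for}\quad\im\la=\sigma\,.
\end{equation}
Combining this with (\ref{lip}) we get
\begin{equation}
|F|\le\frac m2+2\,m^{1-\omega}\qquad\hbox{on }\R\,.
\end{equation}
By the maximum principle, $m$ is the larger of the corresponding suprema over the two edges of $\Sigma$.
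If it is the supremum over the real axis, then $m\le m/2+2m^{1-\omega}$, that is $m\le4^{1/\omega}$.
Otherwise $m\le3\e^{-1/4}$ by Proposition \ref{top}. In both cases $m\le C\e^{-1/4}$, and (\ref{lin}) becomes (\ref{Greal}).

\medskip
\noindent{\bf The bound for $B$.} By (\ref{Greal}),
\begin{equation}\label{Th}
\|\Theta(x,\cdot)\|_{C^3(\R)}\le C\e^{-1/2}\,.
\end{equation}
Put $Z=(\la-S)B$. By Proposition \ref{top}, $|Z|\le C\langle\la\rangle/\e$ for $\im\la=R$.
The contour shift bounds $\widehat{\chi Z}$ for $\xi\le0$, and $\widehat{\chi Z^*}$ for $\xi\ge0$.
For $\xi\ge0$ we use (\ref{id2}) in the form $Z=-Z^*+\p_xS-\Theta$, together with (\ref{Th}) and $|\p_xS|\le c/\e$. As a result, for all $\xi$,
\begin{equation}
|\widehat{\chi Z}(\xi)|\le C\e^{-1}\langle\la_0\rangle\langle\xi\rangle^{-3}\,.
\end{equation}
Thus $|Z|+|\p_\la Z|\le C\langle\la\rangle/\e$ on $\R$. Since $(\la^2-1)B=(\la+S)Z$, estimate (\ref{div}) gives (\ref{Breal}). \qed

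\section{Global regularity}\label{s4}

We keep the setting of Section \ref{s3}. It remains to recover $\p_xS$ from (\ref{id2}).
Put $\gamma(\la)=e^{-\la^2/R^2}$. For $f\in C^1(\R)$ with $f$ and $f'$ bounded, define
\begin{equation}
\ell(f)=\frac12\int_\R\gamma(\la)f(\la)\Big(\frac1{\la-1-i0}-\frac1{\la+1+i0}\Big)d\la\,.
\end{equation}
Then
\begin{equation}\label{ell}
|\ell(f)|\le C\|f\|_{C^1(\R)}\,,\qquad |\ell(1)|\ge\im\ell(1)=\pi e^{-1/R^2}\ge1\,.
\end{equation}
Because of the Gaussian factor, $\ell$ is also defined on smooth functions of polynomial growth.

\begin{prop}\label{rec}
Let $P_\pm=\frac12(1\pm S(t,x))$. Then
\begin{equation}\label{formula}
\ell(1)\,P_+\,\p_xS\,P_-=P_+\Big(\ell(\Theta)+\int\limits_{\im\la=R}\frac{\gamma(\la)B(x,\la)}{\la+1}\,d\la
+\int\limits_{\im\la=-R}\frac{\gamma(\la)B(x,\bar\la)^*}{\la-1}\,d\la\Big)P_-\,.
\end{equation}
Consequently,
\begin{equation}\label{boot}
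[\p_xS(t)]\le\frac{c_1}R\,\e^{-3/2}+C\e^{-1}\,.
\end{equation}
\end{prop}

\pf We have $P_+(\la-S)=(\la-1)P_+$ and $(\la-S)P_-=(\la+1)P_-$. Multiplying (\ref{id2}) by $P_+$ on the left and by $P_-$ on the right, we get
\begin{equation}\label{sand}
P_+\,\p_xS\,P_-=P_+\big(\Theta+(\la-1)B+(\la+1)B^*\big)P_-\,.
\end{equation}
The left-hand side does not depend on $\la$. Apply $\ell$ to (\ref{sand}) and use
\begin{equation}
\ell\big((\la-1)f\big)=\int_\R\frac{\gamma f\,d\la}{\la+1+i0}\,,\qquad
\ell\big((\la+1)f\big)=\int_\R\frac{\gamma f\,d\la}{\la-1-i0}\,.
\end{equation}
For $f=B$ the first contour can be moved up. For $f=B^*$ the second can be moved down. This proves (\ref{formula}).

We now estimate the right-hand side of (\ref{formula}) in the norm $\nrm\cdot$. On the lines $\im\la=\pm R$ we have
$|\la\pm1|\ge R$ and $|\gamma|=e^{1-({\rm Re}\,\la)^2/R^2}$. Hence
\begin{equation}
\int_{\im\la=\pm R}\frac{|\gamma|}{|\la\pm1|}\,|d\la|\le e\sqrt\pi\,.
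\end{equation}
By (\ref{topb}), both integrals in (\ref{formula}) have norm at most $c/(R\e)$.

For the remaining term, note that
\begin{equation}
\p_x\Theta=-B^*\Theta-\Theta B+(G^{-1})^*\,S_0''(x+\la t)\,G^{-1}\,.
\end{equation}
So $|\p_x\Theta|\le C\e^{-3/2}$ by Proposition \ref{real}. Let $|x-x'|=r\e$ and $f=\Theta(x,\cdot)-\Theta(x',\cdot)$.
Then $\sup|f|\le C\e^{-1/2}r$, while $\|f\|_{C^2}\le C\e^{-1/2}$ by (\ref{Th}).
The interpolation inequality $\|f\|_{C^1}^2\le c\,\sup|f|\,\|f\|_{C^2}$ gives $\|f\|_{C^1}\le C\e^{-1/2}r^{1/2}$.
With (\ref{ell}) and (\ref{Th}) this shows that $\nrm{\ell(\Theta)}\le C\e^{-1/2}$.

Finally, $\nrm{P_\pm}\le c$ by Proposition \ref{top}. Since $\p_xS$ anticommutes with $S$,
\begin{equation}
\p_xS=P_+\,\p_xS\,P_-+\big(P_+\,\p_xS\,P_-\big)^*\,.
\end{equation}
Therefore $\nrm{\p_xS(t)}\le c_1/(R\e)+C\e^{-1/2}$, and (\ref{boot}) follows on dividing by $\e^{1/2}$. \qed

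We can now fix the absolute constant $R=\max(2,4c_0,2c_1)$.

\begin{prop}\label{apriori}
Let $S\in C^1([0,T);C_b^\infty)$ solve (\ref{eq}) with a field $h$ as at the beginning of Section \ref{s3}. If $T\le R^{-1}\min(\rho,H^{-2})$, then
\begin{equation}
\sup_{0\le t<T}\|S(t)\|_{C^{3/2}}\le C\,,
\end{equation}
where $C$ depends only on $\|S_0\|_{C^7}$.
\end{prop}

\pf For $t<T$ put $M=1+\sup_{s\le t}[\p_xS(s)]$, which is finite, and $\e=M^{-2/3}$.
Condition (\ref{eps}) holds with this $\e$ at every time $t'\le t$. Applying (\ref{boot}) at all these times gives
\begin{equation}
M\le1+\frac12\,M+CM^{2/3}\,.
\end{equation}
So $M$ is bounded by a constant depending only on $\|S_0\|_{C^7}$. Moreover $|\p_xS|\le cM^{2/3}$ by Proposition \ref{top}. \qed

\noindent\underline{\em Proof of Theorem \ref{main}:}\quad
Suppose that the solution of Proposition \ref{local} has $T_*<\infty$. By (A1), (A2) and $|S|=1$, the field (\ref{h}) is holomorphic and bounded for
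$|\im z|<2\rho$, uniformly for $t<T_*$. By Cauchy's estimates it satisfies (\ref{H}) on $[0,T_*)$ with some $H\ge1$.
Let $\tau$ be as in (\ref{tau}) and put $t_0=\max(0,T_*-\tau)$. Then $S(t_0)\in C_b^\infty$.
Proposition \ref{apriori}, applied with initial time $t_0$, bounds $\|S(t)\|_{C^{3/2}}$ on $[t_0,T_*)$.
This contradicts Proposition \ref{local}, so $T_*=\infty$.

For negative times, note that $-S(-t)$ solves (\ref{eq})--(\ref{h}) with the same kernel and with external field $-b(-t)$. \qed

\paragraph{Scope of the method.} Analyticity of $h$ is needed only to define the transport (\ref{U}) off the real axis, but there it is used in an essential way.
The theorem does not cover an on-site anisotropy $h=J(S(t,x))$, or a field that is merely smooth.
It also gives no bound that is uniform as $t\to\infty$.

\section{Relation to the Dirichlet-to-Neumann operator}\label{s5}

On the circle, $|D|$ is the Dirichlet-to-Neumann operator of the unit disc. Let $\Omega\subset\C$ be a bounded simply connected domain whose boundary is a
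real-analytic Jordan curve. Let $\Lambda_\Omega f$ be the outer normal derivative of the harmonic extension of $f$. The half-wave maps equation on $\p\Omega$ is
\begin{equation}\label{dtn}
\p_tS=\frac i2\,[S,\Lambda_\Omega S]\,.
\end{equation}
Its Hamiltonian is, up to a constant factor, the Dirichlet energy of the harmonic extension of $S$ to $\Omega$.
A conformal map preserves this energy but not the arclength, which defines the Poisson bracket. So it does not reduce (\ref{dtn}) to the equation on the disc.

\begin{prop}\label{domain}
For every smooth $S_0$ on $\p\Omega$ with $S_0^*=S_0$ and $S_0^2=1$, equation (\ref{dtn}) has a unique global smooth solution.
\end{prop}

\pf After a dilation, $\p\Omega$ has length $2\pi$. Let $x$ be the arclength. A conformal map of $\Omega$ onto the unit disc extends analytically across the boundary.
It sends the point $x$ to $e^{i\theta(x)}$, where $\theta$ is real-analytic, $\theta'>0$ and $\theta(x+2\pi)=\theta(x)+2\pi$.
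For periodic $f$, a comparison of Fourier coefficients shows that
\begin{equation}
|D|f(x)=\frac1\pi\,\p_x\int_0^{2\pi}\log\Big|\sin\frac{x-y}2\Big|\,f'(y)\,dy\,.
\end{equation}
By conformal invariance of harmonic functions, $\Lambda_\Omega f=\theta'\cdot\big(|D|(f\circ\theta^{-1})\big)\circ\theta$. That is,
\begin{equation}
\Lambda_\Omega f(x)=\frac1\pi\,\p_x\int_0^{2\pi}\log\Big|\sin\frac{\theta(x)-\theta(y)}2\Big|\,f'(y)\,dy\,.
\end{equation}
Subtracting and integrating by parts, we find that $\Lambda_\Omega-|D|$ has the kernel
\begin{equation}
k(x,y)=-\frac1\pi\,\p_x\p_y\log\frac{\sin\frac12\big(\theta(x)-\theta(y)\big)}{\sin\frac12(x-y)}\,.
\end{equation}
The quotient of sines is positive, real-analytic and $2\pi$-periodic in each variable. Hence $k$ is real-analytic and periodic as well.
The claim follows from Theorem \ref{main} with the kernel (\ref{per}). \qed

In the variable $\theta$, equation (\ref{dtn}) reads
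\begin{equation}
\p_tS=\frac i2\,a(\theta)\,\big[S,|D|S\big]\,,\qquad a=\frac{d\theta}{dx}\,.
\end{equation}
The proof used only the analytic diffeomorphism $\theta$. Any positive real-analytic periodic function $a$ arises from such a diffeomorphism after a rescaling of time.
Thus the half-wave maps equation on the circle with an arbitrary positive analytic speed $a(\theta)$ is globally regular too.

\end{document}
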